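# The extended Riemann–Hilbert isomorphism for all irregular types and all reductive groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Acosta-Humánez, van der Put and Top proved that the extended Riemann–Hilbert map of the degenerate fifth Painlevé family is an analytic isomorphism. We prove this for every connected reductive group, every genus, every admissible family of ramified or unramified irregular types, and all exponents, including resonant ones. The resulting isomonodromy systems are algebraic and have the geometric Painlevé property. A special case is the Riemann–Hilbert conjecture of Bezrukavnikov, Boixeda Alvarez, McBreen and Yun.

## 1. Introduction

The paper [APT] studies rank two connections on $\mathbb P^1$ with two regular singular points and one point of slope $1/2$. Its main theorem is that
$$\mathrm{RH}^+:\mathcal M^+(\theta_0,\theta_1)\times_T\tilde T\longrightarrow \mathcal R^+(s_0,s_1)\times\tilde T$$
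is an analytic isomorphism. Other Painlevé families have been treated one at a time, for example in [PT].

**Previous results.** The strongest general results I know are the following.

* For logarithmic $GL_r$-connections, Inaba [I1] proved the geometric Painlevé property for all exponents. Yamakawa [Ya] refined the Betti side, and Boalch [B1] gave the local tame correspondence for reductive groups.
* Inaba and Saito [IS] proved the isomorphism for unramified irregular $GL_r$-connections with generic, non-resonant and irreducible exponents.
* For generic ramified $GL_r$-connections, moduli spaces are constructed in [I2, IK]. Inaba [I2] also constructs the isomonodromy foliation, and states that he does not establish the Riemann–Hilbert correspondence.
* For reductive groups, Bezrukavnikov, Boixeda Alvarez, McBreen and Yun [BBMY] construct a Riemann–Hilbert map for homogeneous irregular types on $\mathbb P^1$. They conjecture that it is an analytic isomorphism.

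For individual connections, the Deligne–Malgrange–Sibuya equivalence of categories is known for all reductive groups [B2, BY, HS]. For $GL_r$, local moduli of fixed formal type are treated in [BV2] and deformations of a single connection in [Mo]. A stack-level form of the classical $GL_r$ correspondence is quoted in [GK, §11.2]. For the variation of the Betti spaces see [B2, BDR].

**What is new.** Theorem A is an isomorphism of moduli stacks over the whole deformation space, including their singular and non-reduced points. It allows, simultaneously, any reductive group, ramification, several levels, repeated exponential factors, resonance and reducibility. Corollary B proves the conjecture of [BBMY].

**Sources of the method.** The treatment of resonance follows [BV1, B1], and the level groups generalise those of [BBMY]. Lemmas 3 and 4 are versions, with a structure group and parameters, of the Hukuhara–Sibuya and Malgrange–Sibuya theorems [Si]. We prove them in the form needed. The description of isomonodromy by regluing is in the spirit of [BF].

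## 2. Statement

### 2.1. The data

Let $G$ be a connected complex reductive group, viewed as a matrix group, with Cartan subalgebra $\mathfrak t\subset\mathfrak g$. Let $T$ be a smooth connected variety with universal cover $\tilde T$. Let $C\to T$ be a smooth projective family of connected curves of genus $g$ with $n\ge1$ disjoint sections, the *poles*. Each pole has an algebraic relative local coordinate $z$ and the following data. We usually omit the index of the pole.

**Ramification.** Fix $N\ge1$ and $\sigma\in G$ with $\sigma^N=1$. Put $w^N=z$, $\zeta=e^{2\pi i/N}$ and $\partial=w\,d/dw$. A function or series $f$ is *equivariant* if $f(\zeta w)=\sigma f(w)\sigma^{-1}$.

**Irregular type.** Fix an equivariant $Q=\sum_{j=1}^kQ_jw^{-j}$, with $k\ge1$ and regular maps $Q_j:T\to\mathfrak t$, which may be zero. We assume that $Q$ is *admissible*: for each root $\alpha$, the pole order $k_\alpha\ge0$ of $\alpha(Q)$ is constant on $T$. Put
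$$\mathfrak g_j=\mathfrak t\oplus\bigoplus_{k_\alpha\le j}\mathfrak g_\alpha,\qquad \mathfrak h=\mathfrak g_0,\qquad \mathfrak m_j=\bigoplus_{k_\alpha=j}\mathfrak g_\alpha\ \ (j\ge1),\qquad \mathfrak m=\bigoplus_j\mathfrak m_j .$$
Let $H$ be the Levi subgroup with Lie algebra $\mathfrak h$. The algebra $\mathfrak g_j$ is the centraliser of $Q_{j+1},\dots,Q_k$, and $\mathfrak m_j=[Q_j,\mathfrak g_j]$. So these spaces are stable under $H$ and $\sigma$, and $\operatorname{ad}Q_j$ is invertible on $\mathfrak m_j$.

**Residue condition.** Fix $(P,\lambda,\mathfrak n)$ of one of two types.

* *Parabolic:* $P$ is a parabolic subgroup of $(H^\sigma)^\circ$ with nilradical $\mathfrak n$, and $\lambda$ is any element of the centre of a Levi subalgebra of $\operatorname{Lie}P$.
* *Framed* (allowed when $H$ is a torus): $P=1$, $\lambda=0$ and $\mathfrak n=\mathfrak h^\sigma$.

### 2.2. The de Rham stack

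Define
$$\mathcal K=P\ltimes\exp\Big\{X\in\prod_{j\ge1}w^j\mathfrak g_j\text{ equivariant}\Big\},$$
$$\mathcal A=\{\partial Q+B:\ B\in\mathfrak g[[w]]\text{ equivariant},\ B(0)\in\lambda+\mathfrak n+\mathfrak m\}.$$
The gauge action $f[A]=fAf^{-1}+(\partial f)f^{-1}$ satisfies
$$e^X[A]-A=\frac{e^{\operatorname{ad}X}-1}{\operatorname{ad}X}\big(\partial X-[A,X]\big).\tag{1}$$
For $X\in\prod w^j\mathfrak g_j$, the bracket $[\partial Q,X]$ is a power series with constant term in $\mathfrak m$. Hence $\mathcal K$ preserves $\mathcal A$.

Let $\mathcal C$ be the root stack of $C$, of order $N$ at each pole. An object of $\mathcal M$ over a $T$-scheme $S$ consists of:

* a $G$-bundle $E$ on $\mathcal C_S$ with a relative connection $\nabla$ off the poles;
* at each pole, a $\mathcal K$-torsor of formal frames, the *level frames*, in which $\zeta$ acts by $\sigma$ and $\nabla_\partial=\partial-A$ with $A\in\mathcal A$.

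The group $\mathcal K$ contains every equivariant $f\equiv1\bmod w^k$, so these are conditions on finite jets. Thus $\mathcal M$ is an algebraic stack, locally of finite type over $T$.

### 2.3. Models

Put $s=\sigma^{-1}e^{2\pi i\lambda/N}$ and
$$\mathfrak h(j)=\{x\in\mathfrak h:\operatorname{Ad}_\sigma x=\zeta^jx,\ [\lambda,x]=jx\},\qquad \mathfrak h_+=\bigoplus_{j>0}\mathfrak h(j).$$
Then $\mathfrak h^s=\bigoplus_{j\in\mathbb Z}\mathfrak h(j)$. Define
$$P_\lambda=Z_P(\lambda)\ltimes\exp\mathfrak h_+,\qquad \mathfrak n_\lambda=(\mathfrak n\cap\mathfrak h(0))\oplus\mathfrak h_+ .$$
In the parabolic case, $P_\lambda$ is a parabolic subgroup of $(H^s)^\circ$ with nilradical $\mathfrak n_\lambda$. In the framed case, $P_\lambda=1$ and $\mathfrak n_\lambda=\mathfrak h^\sigma$.

For $p\in P_\lambda$ and $\nu\in\mathfrak n_\lambda$, put $\hat p=w^\lambda pw^{-\lambda}\in\mathcal K$, $\hat\nu=w^\lambda\nu w^{-\lambda}$, and
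$$A_\nu=\partial Q+\lambda+\hat\nu\in\mathcal A,\qquad \Phi_\nu=e^Qw^\lambda w^\nu,\qquad h_\nu=s\,e^{2\pi i\nu/N}.$$
We view $\Phi_\nu$ as an $H$-valued function of $\log w$, so that $\zeta w$ means $\log w+2\pi i/N$. Direct computation gives
$$\partial\Phi_\nu=A_\nu\Phi_\nu,\qquad \Phi_\nu(\zeta w)=\sigma\Phi_\nu(w)h_\nu,\qquad \hat p\,\Phi_\nu=\Phi_{p\nu p^{-1}}\,p.\tag{2}$$

A *normalisation* is a level frame in which $A=A_\nu$ for some $\nu$. Relative to a given level frame, it is an $f\in\mathcal K$ with $A=f[A_\nu]$. Let $\mathcal M^\sharp$ classify objects with a normalisation at every pole. By Lemma 1 below, it is a torsor over $\mathcal M$ under $\mathbf P=\prod_iP_{\lambda_i}$. A horizontal automorphism that is formally trivial at one pole is trivial, so $\mathcal M^\sharp$ is an algebraic space.

### 2.4. The Betti stack

For $k_\alpha>0$, put $\rho_\alpha(\theta,t)=\operatorname{Re}\big(\alpha(Q_{k_\alpha}(t))e^{-ik_\alpha\theta}\big)$. A direction $\theta\in\mathbb R$ is *generic* for $t$ if no $\rho_\alpha(\theta,t)$ vanishes. The roots with $\rho_\alpha<0$ then define the unipotent radical $U_\theta$ of a parabolic subgroup with Levi factor $H$.

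A *mesh* for $t$ is a sequence $(\theta_j)_{j\in\mathbb Z}$ of generic directions such that
$$0<\theta_j-\theta_{j-1}<\pi/k,\qquad \theta_{j+m}=\theta_j+2\pi/N$$
for some $m$. Put $I_j=[\theta_{j-1},\theta_j]$, $U_j=U_{\theta_j}$ and $V_j=U_{j-1}\cap U_j$. Note that $U_{j+m}=h_\nu^{-1}U_jh_\nu$.

Fix $t_0\in T$ and a mesh for $t_0$ at each pole. Let $Z$ be the complex space of tuples $a_l,b_l,c_i\in G$, $\nu_i\in\mathfrak n_{\lambda_i}$, $u_{ij}\in U_{ij}$ satisfying
$$\prod_{l=1}^g[a_l,b_l]\ \prod_{i=1}^n c_i^{-1}h_{\nu_i}u_{im_i}\cdots u_{i1}c_i=1.\tag{3}$$
Put $\Gamma=G\times\prod_i\prod_{j=1}^{m_i}V_{ij}$. The group $\mathbf P\ltimes\Gamma$ acts on $Z$ as follows.

* $\gamma\in G$ conjugates the $a_l,b_l$ and sends $c_i$ to $c_i\gamma^{-1}$.
* $p\in P_\lambda$ conjugates $\nu$ and the $u_j$, and sends $c$ to $pc$.
* $(v_j)$ sends $c$ to $v_1c$ and $u_j$ to $v_{j+1}u_jv_j^{-1}$, where $v_{m+1}=h_\nu^{-1}v_1h_\nu$.

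Set $\mathcal R^\sharp=[Z/\Gamma]$ and $\mathcal R=[Z/(\mathbf P\ltimes\Gamma)]$. These stacks are algebraic if all poles are parabolic.

### 2.5. The theorem

**Theorem A.** *For all data as above, the following hold.*

**(a)** *Taking monodromy and Stokes data gives a $\mathbf P$-equivariant isomorphism $\mathcal M^{\sharp,\mathrm{an}}\times_T\tilde T\cong\mathcal R^\sharp\times\tilde T$, and hence an isomorphism of analytic stacks*
$$\mathrm{RH}^+:\ \mathcal M^{\mathrm{an}}\times_T\tilde T\ \xrightarrow{\ \sim\ }\ \mathcal R\times\tilde T .$$

**(b)** *The resulting flat connection on $\mathcal M^\sharp\to T$ is algebraic. A holomorphic section is horizontal if and only if, locally on $T$, its connection extends to a flat meromorphic connection on the total space that equals $d-dQ-(\lambda+\hat\nu)\,dw/w$ in each normalisation.*

**(c)** *(Geometric Painlevé property.) Every horizontal germ extends to $\tilde T$. A regular function on a Zariski open subset meeting this leaf restricts to a meromorphic function on $\tilde T$.*

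**(d)** *If all poles are parabolic, $\mathcal M\to T$ is smooth at every object whose infinitesimal automorphisms are just the centre of $\mathfrak g$.*

**(e)** *Let $G=GL_r$. Consider an open substack defined by inequalities on $\nabla$-invariant subbundles that involve only their ranks, degrees and fibres at the poles. It is a union of leaves. In particular, (c) holds on the parabolically stable locus for any weights.*

**No formal type is excluded.** Formal connections are classified by an irregular type $Q$ and a formal monodromy $h$ with $Q(\zeta w)=h^{-1}Q(w)h$ [BV1, BY]. The semisimple part of $h$ generates a group whose closure is the product of a finite group and a torus in $H$. After enlarging $N$, it therefore has the form $\sigma^{-1}e^{2\pi i\lambda/N}$. If $P$ is a Borel subgroup, so is $P_\lambda$, and the unipotent part of $h$ can be conjugated into $\exp\mathfrak n_\lambda$.

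**The case of [APT].** Take $G=SL_2$, $T=\mathbb C^*$ and the poles $0,1,\infty$ of $\mathbb P^1$. At $0$ and $1$, take $N=1$, $Q=0$, $P$ a Borel subgroup and $\lambda=\operatorname{diag}(\theta/2,-\theta/2)$, with $\theta$ the exponent of [APT]. At $\infty$, take $N=4$, $\sigma=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$ and $Q=\operatorname{diag}(-2t,2t)w^{-2}$. At a finite pole, $P_\lambda$ is a Borel subgroup of $G$ exactly when $\theta\in\mathbb Z$. This gives the invariant line in $\mathcal R^+(s_0,s_1)$.

## 3. Formal reduction

Fix an integer $M>k$ such that every eigenvalue of $\operatorname{ad}\lambda$ has modulus less than $M-1$.

**Lemma 1.** *Work over any $\mathbb C$-algebra $R$ with a map $\operatorname{Spec}R\to T$.*

1. *Every $A\in\mathcal A$ equals $f[A_\nu]$ for some $f\in\mathcal K$ and $\nu\in\mathfrak n_\lambda$.*
2. *If $A\equiv A_\nu\bmod w^M$, one can take this $\nu$ and $f\equiv1\bmod w^M$.*
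3. *If $f\in\mathcal K$ and $f[A_\nu]=A_{\nu'}$, then $f=\hat p$ for a unique $p\in P_\lambda$, and $\nu'=p\nu p^{-1}$.*

*Proof.* Write $A=\partial Q+\sum_{l\ge0}B_lw^l$. We normalise $B_0,B_1,\dots$ in turn.

Let $x\in\mathfrak m_j$ with $w^{l+j}x$ equivariant. By (1), the element $\exp(w^{l+j}x)\in\mathcal K$ changes $A$ by $j[Q_j,x]w^l+O(w^{l+1})$. Since $\operatorname{ad}Q_j$ is invertible on $\mathfrak m_j$, we can remove the $\mathfrak m$-part of $B_l$.

For $l=0$ this leaves $B_0\in\lambda+\mathfrak n$. In the parabolic case, conjugate by $\exp\mathfrak n$, one step of the lower central series at a time, to reach $B_0\in\lambda+(\mathfrak n\cap\mathfrak h(0))$. In the framed case this already holds.

For $l\ge1$, an equivariant $\exp(w^lx)$ with $x\in\mathfrak h$ changes $B_l$ by $(l-\operatorname{ad}B_0)x$. On $\mathfrak h$, the operator $\operatorname{ad}(B_0-\lambda)$ is nilpotent and commutes with $\operatorname{ad}\lambda$. So we can reach $B_l\in\mathfrak h(l)$.

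The product of these transformations converges $w$-adically, which proves part 1. Part 2 follows because $\mathfrak h(l)=0$ for $l\ge M$.

For part 3, write $f=e^Xf_0$ with $X\in w\mathfrak m[[w]]$ and $f_0\in H[[w]]$. Put $A'=f_0[A_\nu]$ and $D=\partial-\operatorname{ad}A'$. The series $e^X[A']-A'$ is $\mathfrak h$-valued, while $DX$ is $\mathfrak m$-valued. By (1) they have the same lowest term, so $DX=0$. The operator $D$ preserves each $\mathfrak m_j((w))$ and has invertible leading coefficient there. Hence $X=0$, and
$$(\partial-\operatorname{ad}\lambda)f=\hat\nu'f-f\hat\nu .$$

In the framed case, this says $\partial\log f=\nu'-\nu$ with $f(0)=1$, so $f=1$.

In the parabolic case, the operator $f\mapsto\hat\nu'f-f\hat\nu$ on matrix series is nilpotent and commutes with $\partial-\operatorname{ad}\lambda$. The latter is semisimple in each degree, so $(\partial-\operatorname{ad}\lambda)f=0$. Thus $f(0)\in Z_P(\lambda)$ and $\log(f(0)^{-1}f)\in\bigoplus_{j>0}w^j\mathfrak h(j)$. This means $f=\hat p$, and (2) gives $\nu'$. ∎

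## 4. Sectorial analysis in families

Let $S$ be a complex space over $T$, possibly non-reduced.

We use relative GAGA [Ha, Ch. VIII]: on a projective scheme over $\mathcal O_{S,o}$, coherent algebraic sheaves are equivalent to germs of coherent analytic sheaves along the closed fibre. This applies to our objects. Vector bundles on $\mathcal C$ are periodic chains of bundles on $C$, $G$-bundles are exact tensor functors, connections split a twisted Atiyah sequence, and level structures are finite jets. Since $\mathcal O_{S,o}$ is henselian, $\mathcal M(\mathcal O_{S,o})$ is the groupoid of germs of maps to $\mathcal M^{\rm an}$. So $\mathcal M^{\rm an}$ is the stack of analytic families.

Locally on $S$, a level frame can be chosen convergent. To see this, linearise the $\mu_N$-action in fibre coordinates by averaging, and truncate a formal level frame. Fix such a frame and a normalisation $A=f[A_\nu]$, and write $\Phi=\Phi_\nu$. By truncating $X$ in $f=f(0)e^X$, we can change the convergent frame so that $f\equiv1$ to any prescribed order.

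Let $Y$ be a $G$-valued solution of $\partial Y=AY$, holomorphic in $\log w$ and on $S$. Call $Y$ *adapted* on a compact interval $I$ if, after restriction to each Artinian subspace of $S$,
$$Y\Phi^{-1}=f+O(w^M)\qquad(w\to0,\ \arg w\in I).$$
Here $f$ is read as its Taylor polynomial. This notion is independent of the convergent frame and is stable under base change. Over a manifold, a locally uniform estimate implies it, by Cauchy's inequalities.

**Lemma 2.** *Let $R$ be a local Artinian algebra, $c\in G(R)$, and $\theta$ a generic direction. If $\Phi c\Phi^{-1}=1+O(w^M)$ on the ray $\arg w=\theta$, then $c\in U_\theta(R)$. Conversely, if $c\in V_j(R)$, then $\Phi c\Phi^{-1}=1+O(w^l)$ on $I_j$ for every $l$.*

*Proof.* Let $U_\theta^-$ be the opposite unipotent group. The open cell $U_\theta^-HU_\theta$ contains $1$ and is stable under conjugation by $H$. So $c=u^-c_0u$, and the $\Phi$-conjugate of each factor is $1+O(w^M)$.

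Along the ray, $\operatorname{Ad}\Phi^{-1}$ decays exponentially on $\operatorname{Lie}U_\theta^-\otimes R$, since nilpotents in $R$ contribute only factors of moderate growth. On $\mathfrak h\otimes R$ it is $O(|w|^{1-M})$, since $\operatorname{ad}\nu$ is nilpotent there. Take logarithms of the first two conjugated factors, apply $\operatorname{Ad}\Phi^{-1}$, and let $w\to0$. This gives $u^-=c_0=1$.

For the converse, each $\rho_\alpha$ has at most one zero in $I_j$, and that zero is simple. So the roots of $V_j$ have $\rho_\alpha<0$ throughout $I_j$. ∎

**Lemma 3.** *Suppose the mesh is generic at all points of $S$. Then the solutions adapted on $I_j$ form a $V_j$-torsor over $S$. They satisfy $Y\Phi^{-1}=f+O(w^l)$ for every $l$.*

*Proof.* By Lemma 2, the first claim reduces to local existence. The second then follows, because the torsor for a larger $M$ is contained in the torsor for $M$.

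*Step 1: existence near one direction.* Fix $o\in S$ and any $\theta\in\mathbb R$. Embed a neighbourhood of $o$ in a polydisc and extend $t$ and $\nu$ to it. Let $K$ bound $\|\operatorname{ad}(\lambda+\hat\nu)\|$ for $|w|\le1$, and choose an integer $\mu>\max(M,K+1)$. Choose the frame so that $B=A-A_\nu$ is divisible by $w^\mu$, and extend $w^{-\mu}B$ as well. We may now assume that $S$ is a small polydisc.

Write $w=e^{i\theta-\xi}$ with $\xi=x+iy$, and set
$$\Omega=\{x>x_0,\ |y|<\min(\epsilon,\eta(x-x_0))\}.$$
Split $\mathfrak g$ into $\mathfrak h$ and the nonzero weight spaces of the centre of $\mathfrak h$. On such a weight space, $\operatorname{ad}Q$ is a scalar $q$ with
$$dq/d\xi=\kappa e^{l\xi}(1+O(e^{-x})),\qquad 1\le l\le k,\quad \kappa(o)\ne0 .$$
For each summand, choose paths in $\overline\Omega$ ending at $\xi$ as follows.

* If $\operatorname{Re}\kappa(o)<0$, use the segment from the vertex $x_0$.
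* If $\operatorname{Re}\kappa(o)>0$, and also on $\mathfrak h$, use the horizontal ray from $+\infty$.
* If $\kappa(o)=\mp i|\kappa(o)|$, come from $+\infty$ along the edge $y=\pm\epsilon$, then follow the line of slope $\pm\eta$ through $\xi$.

Choose $\eta$ small, then $\epsilon\ll\eta/k$, then $S$ small and $x_0$ large. On every path, $x$ is monotone and $|d\xi|\le2|dx|$. On the nonzero weight spaces, $\operatorname{Re}q$ decreases along the path by at least $\delta e^{x_0}|dx|$, with $\delta>0$ independent of $x_0$. In the third case, with the upper sign, this follows from $\operatorname{Re}(-ie^{ily}e^{i\phi})=\sin(ly+\phi)$. This is positive for $\phi=\arctan\eta$ and $|y|\le\epsilon$, and also for $\phi=0$ and $y=\epsilon$. The lower sign is symmetric.

Integrate each component along its path to define
$$(JX)(\xi)=-\int^\xi\operatorname{Ad}\big(\Phi(\xi)\Phi(\xi')^{-1}\big)X(\xi')\,d\xi'.$$
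The kernel is bounded by $e^{(2K-\delta e^{x_0})|x-x'|}$ on the nonzero weight spaces, and by $e^{K(x'-x)}$ on $\mathfrak h$.

Consider the Banach space of functions holomorphic on $\Omega\times S$ and continuous on $\overline\Omega\times S$, with norm $\sup e^{\mu x}|X|$. By these bounds and Cauchy's theorem, $J$ acts on this space as a right inverse of $\partial-\operatorname{ad}A_\nu$. Its norm stays bounded as $x_0\to\infty$.

By (1), we have $e^X[A_\nu]=A$ provided
$$X=J\Big(\frac{\operatorname{ad}X}{e^{\operatorname{ad}X}-1}B\Big).$$
The norm of $B$ stays bounded as $x_0\to\infty$. For large $x_0$, the right side therefore preserves a ball of fixed radius and has Lipschitz constant $O(e^{-\mu x_0})$ on it. Its fixed point gives a solution $Y=e^X\Phi$ adapted near $\theta$.

*Step 2: merging.* By compactness, after shrinking $S$ we can subdivide $I_j$ at generic directions so that each piece carries an adapted solution.

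Let $Y'$ and $Y''$ be adapted on adjacent intervals $[\theta',\theta]$ and $[\theta,\theta'']$ in $I_j$. By Lemma 2, $Y'=Y''u$ with $u\in U_\theta(S)$. Put $V'=U_{\theta'}\cap U_\theta$ and $V''=U_\theta\cap U_{\theta''}$.

Each $\rho_\alpha$ changes sign at most once in $I_j$, so $\operatorname{Lie}V'+\operatorname{Lie}V''=\operatorname{Lie}U_\theta$. The orbit $V''V'$ is therefore open in $U_\theta$. It is also closed, being an orbit of a unipotent group on an affine variety. So multiplication $V''\times V'\to U_\theta$ is smooth and surjective, and locally $u=v''v'$. Then $Y'v'^{-1}=Y''v''$ is adapted on the union. Repeating this gives a solution adapted on $I_j$. ∎

Given adapted $Y_1,\dots,Y_m$, define the remaining $Y_j$ by
$$Y_{j+m}(\zeta w)=\sigma Y_j(w)h_\nu.\tag{4}$$
They are adapted by (2). By Lemma 2,
$$Y_j=Y_{j+1}u_j,\qquad u_j\in U_j(S),\qquad u_{j+m}=h_\nu^{-1}u_jh_\nu.\tag{5}$$
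The monodromy of $Y_1$ around $z=0$ is thus $h_\nu u_m\cdots u_1$.

**Lemma 4.** *Locally on $S$, every tuple $(\nu,u_1,\dots,u_m)$ arises in this way from a convergent $A\in\mathcal A$.*

*Proof.* The tuple and the map to $T$ together form a map from $S$ to a manifold. By pullback, it suffices to treat a small polydisc $S$ in that manifold.

Extend the $u_j$ to all $j$ by (5). Let $\Sigma_j$ be open sectors of radius $r$, slightly wider than the $I_j$, such that only consecutive ones overlap. On $\Sigma_j\cap\Sigma_{j+1}$, the function $y_j=\operatorname{Ad}_\Phi\log u_j$ is $O(w^l)$ for every $l$, uniformly on $S$. We will solve
$$\log\big(e^{-X_{j+1}}e^{X_j}\big)=y_j.\tag{6}$$

Rescale $w$ so that the sectors have radius $1$, and put $L=M+k+1$. Let $\mathcal E^0$ be the Banach space of families of holomorphic maps $X_j:\Sigma_j\times S\to\mathfrak g$ with $X_{j+m}(\zeta w)=\operatorname{Ad}_\sigma X_j(w)$ and norm $\sup|w|^{1/2-L}|X_j|$. Define $\mathcal E^1$ in the same way on the overlaps. Since $\sigma^N=1$, these families live on the punctured $w$-disc.

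As $r\to0$, the rescaled family $y$ tends to $0$ in $\mathcal E^1$. The left side of (6) is holomorphic near $0\in\mathcal E^0$, with differential $X\mapsto(X_j-X_{j+1})$. By the inverse function theorem, it suffices to find a bounded right inverse of this differential.

Given any $y\in\mathcal E^1$, angular cutoff functions give smooth $\tilde X_j$ with $\tilde X_j-\tilde X_{j+1}=y_j$. The functions $\partial\tilde X_j/\partial\bar w$ glue to a function $b$ with $|b|\le\mathrm{const}\,\|y\|\,|w|^{L-3/2}$. Put
$$v(w)=\frac1\pi\int_{|\xi|<1}\Big(\frac w\xi\Big)^L\frac{b(\xi)}{w-\xi}\,d^2\xi .$$
Then $\partial v/\partial\bar w=b$. By scaling,
$$\int_{\mathbb C}|\xi|^{-3/2}|w-\xi|^{-1}d^2\xi=\mathrm{const}\,|w|^{-1/2},$$
so $|v|\le\mathrm{const}\,\|y\|\,|w|^{L-1/2}$. The family $\tilde X_j-v$, averaged over $\mu_N$, is the required right inverse. So (6) is solvable for small $r$.

Return to the original coordinate and put $Y_j=e^{X_j}\Phi$. These functions satisfy (4) and (5). Hence $A=e^{X_j}[A_\nu]$ is independent of $j$ and equivariant. Cauchy's inequalities give $A-A_\nu=O(|w|^{M+1/2})$, so $A$ is meromorphic and lies in $\mathcal A$. By Lemma 1(2), $A=f[A_\nu]$ with $f\equiv1\bmod w^M$. The $Y_j$ are adapted for this $f$. ∎

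## 5. Proof of Theorem A

### Part (a)

Let $\Delta\subset T$ be a ball on which a chosen mesh at each pole stays generic. Shrink it so that we can choose continuously a base point, standard loops, and paths to the poles.

A *marking* of a family in $\mathcal M^{\sharp,\rm an}(S)$ over $\Delta$ consists of a frame $Y_*$ at the base point and adapted solutions $Y_1,\dots,Y_m$ at each pole. By Lemma 3, markings form a $\Gamma$-torsor.

A marking gives a point of $Z(S)$. The $a_l,b_l$ are monodromies of $Y_*$, the $u_{ij}$ come from (5), and $Y_*=Y_{i1}c_i$ along the $i$th path. Equation (3) is the relation in the fundamental group. Changes of marking and of normalisation give the action of §2.4, by (2) and (4).

We show that this map from marked families to $Z\times\Delta$ is an isomorphism. We use that relative flat bundles on the punctured curves are equivalent to their monodromy, also over non-reduced $S$ [De, I.2.23].

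*It is locally surjective.* Given a point of $Z(S)$, form the relative flat bundle with the monodromy in (3). Lemma 4 gives a connection near each pole with the matching local monodromy. Glue them by $Y_*=Y_{i1}c_i$.

*It is fully faithful.* Suppose two marked families give the same point. Off the poles there is a unique horizontal isomorphism $\varphi$ matching the frames $Y_*$, and it matches all the $Y_j$. Near a pole, in convergent level frames, $\varphi$ is equivariant and
$$\varphi=Y_j'Y_j^{-1}=f'f^{-1}+O(w^M)$$
in all directions, on each Artinian subspace of $S$. The negative Laurent coefficients of $\varphi^{\pm1}$ thus vanish on all Artinian subspaces, and hence vanish. So $\varphi$ extends over the pole.

Similarly $f'^{-1}\varphi f\equiv1\bmod w^M$, so this element lies in $\mathcal K$. It fixes $A_\nu$, so it equals some $\hat p$ by Lemma 1(3). Since $\mathfrak h(j)=0$ for $j\ge M$, the congruence forces $p=1$. Hence $\varphi$ preserves the level structures and the normalisations.

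Dividing by $\Gamma$ gives a $\mathbf P$-equivariant chart
$$\mathcal M^{\sharp,\rm an}|_\Delta\cong[Z/\Gamma]\times\Delta.\tag{7}$$

Near a point where two charts overlap, their choices are related by the following changes and their inverses.

* Refining a mesh inserts entries $u=1$.
* Shifting its indices replaces $(c,u_1,\dots,u_m)$ by $(u_1c,u_2,\dots,u_m,h_\nu^{-1}u_1h_\nu)$.
* Changing the base point or the paths replaces $a_l,b_l,c_i$ by words in the $a,b,c,h_\nu,u$.

None of these formulas involves $t$. So the transition maps of (7) are locally constant in $t$. Objects of $\mathcal M^\sharp$ have no nontrivial automorphisms, so these are maps of sheaves of sets and satisfy the strict cocycle condition. Continuation along paths now gives a $\mathbf P$-equivariant trivialisation over $\tilde T$. Dividing by $\mathbf P$ gives $\mathrm{RH}^+$. ∎

### Part (b)

*Algebraicity.* Let $S\to\mathcal M^\sharp$ be an affine étale chart with structure map $t:S\to T$. Let $\delta$ be a local algebraic vector field on $T$, and let $\varepsilon^2=0$. We construct algebraically a family over $t+\varepsilon\delta:S[\varepsilon]\to T$ whose Betti coordinates do not depend on $\varepsilon$.

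Lift $\delta$ to vector fields $\delta_a$ on a Zariski cover of $C$. Arrange that only one chart meets each pole, and that $\delta_az=0$ on it. These lifts identify the charts of the displaced curve with those of the constant one. Transport $(E,\nabla)$ to each chart. On overlaps, glue by first-order parallel transport along the vertical field $\delta_a-\delta_b$. This preserves flat frames and their monodromy.

At each pole, modify the bundle by applying the equivariant gauge transformation $e=1+\varepsilon\,\delta Q$ to the normalisation. The modified bundle depends only on a finite jet of the normalisation, so it is algebraic. Moreover, $e\Phi_\nu$ is the model solution at $t+\varepsilon\delta$.

Choose a convergent frame with $f\equiv1\bmod w^{M+k}$. By Lemma 3, $F_j=Y_j\Phi_\nu^{-1}=1+O(w^{M+k})$. In the modified frame the same solutions are
$$eY_j=(eF_je^{-1})\,e\Phi_\nu .$$
Both $eF_je^{-1}$ and the new normalisation $efe^{-1}$ are $1+O(w^M)$. So these solutions remain adapted, and the point of $Z$ is unchanged. The horizontal lift of $\delta$ is therefore algebraic.

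*Horizontal implies integrable.* For a horizontal section, choose locally a marking whose point of $Z$ is constant. Declare its frames flat in all directions. Near a pole, the $T$-part of the resulting connection matrix is
$$\Xi=(d_TY_j)Y_j^{-1}=(d_TF_j)F_j^{-1}+F_j(d_TQ)F_j^{-1}.$$
It is independent of $j$. By Lemma 3, applied on first-order neighbourhoods, it has asymptotic expansion $(d_Tf)f^{-1}+f(d_TQ)f^{-1}$ in every direction. So it is meromorphic and has the stated form.

*Integrable implies horizontal.* Suppose such an extension is given, with $T$-part $\Xi$. Flatness makes $\nu$ constant. It also makes $\omega_j=Y_j^{-1}(d_TY_j-\Xi Y_j)$ a flat connection form independent of $w$. In the frame chosen above,
$$\Phi\,\omega_j\Phi^{-1}=F_j^{-1}(d_TF_j+F_j\,d_TQ-\Xi F_j)=O(w^M).$$
Lemma 2 over $\mathbb C[\varepsilon]$ shows that $\omega_j$ takes values in $\operatorname{Lie}V_j$. We can therefore change the marking locally so that all the $Y_j$, and $Y_*$, are flat in all directions. The point of $Z$ is then constant. ∎

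### Part (c)

The first claim follows from (a). For the second, the preimage of the complement of the open subset is a proper analytic subset of the connected manifold $\tilde T$, so it is nowhere dense. Near any point, lift the leaf to an affine étale chart. There the function is a quotient of regular functions whose denominator does not vanish identically on the leaf. ∎

### Part (d)

By (7), it suffices to show that $Z$ is smooth at the corresponding point. Let $W$ be the left side of (3), as a function of unconstrained variables. Since the $u_{ij}$ and $e^{2\pi i\nu_i/N_i}$ are unipotent and $Z\neq\emptyset$, it takes values in $[G,G]$. We show that it is a submersion onto $[G,G]$ at our point.

Fix a nondegenerate invariant form, and let $x\in[\mathfrak g,\mathfrak g]$ be orthogonal to the image of $dW$. Varying the $a_l,b_l,c_i$ in order shows that $x$ commutes with all $a_l,b_l$ and with all local monodromies.

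At a pole, put $x_1=\operatorname{Ad}_cx$ and $x_{j+1}=\operatorname{Ad}_{u_j}x_j$. Then $\operatorname{Ad}_{h_\nu}x_{m+1}=x_1$. Varying $u_j$ gives
$$x_j,\ x_{j+1}\in(\operatorname{Lie}U_j)^\perp=\mathfrak h\oplus\operatorname{Lie}U_j .$$
Hence $x_j\in y+\operatorname{Lie}V_j$ for a single $y\in\mathfrak h$, and $y$ commutes with $h_\nu$. By Jordan decomposition, $y\in\mathfrak h^s$ and $[y,\nu]=0$. Varying $\nu$ gives $y\perp\mathfrak n_\lambda$, so $y\in\operatorname{Lie}P_\lambda$.

These elements form an infinitesimal automorphism of the point. By hypothesis $x$ is central, so $x=0$. ∎

### Part (e)

The set of points of a leaf where the inequalities fail is closed. We show that it is open. Let $E'$ be an invariant subbundle violating them at $t_1$.

In a normalisation, the completion $\hat E'$ is the direct sum of its intersections with the eigenspaces of $Q(t_1)$. This is because formal connections with different exponential factors have no common subquotient. By admissibility, these eigenspaces do not depend on $t$.

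Off the poles, the flat connection of (b) extends $E'$ over every infinitesimal neighbourhood of $t_1$. Near a pole, the transport at fixed $w$ is meromorphic and equals $e^{Q(t)-Q(t_1)}$ in the normalisation. It therefore preserves $\hat E'[w^{-1}]$. So the extended subbundle continues across the pole, with constant completion $\hat E'$.

We obtain a formal section of the relative Douady space of invariant subbundles with the given fibres at the poles. By Artin's theorem [Ar], analytic equations with a formal solution have a convergent solution with the same initial value. So there is a section near $t_1$. Its subbundles have the same rank, degree and fibres, and violate the same inequality. ∎

## 6. The conjecture of Bezrukavnikov, Boixeda Alvarez, McBreen and Yun

We recall the setting of [BBMY]. Let $\tau$ be the coordinate at $\infty\in\mathbb P^1$. A rational cocharacter $x$ defines a Moy–Prasad grading of $\mathfrak g[\tau^{\pm1}]$, in which $\tau^{-l}\mathfrak g_\alpha$ has degree $\alpha(x)+l$. Let $\psi$ be regular semisimple and homogeneous of degree $\varrho>0$.

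Let $\mathbf K_\infty=\mathbf P_\infty(\varrho)\,\mathbf C_\infty^+$ be the product of the Moy–Prasad subgroup of depth $\varrho$ and the pro-unipotent part of the centraliser of $\psi$. The space $\mathcal M_{\mathrm{dR},\psi}$ classifies $G$-connections on $\mathbb P^1$ with:

* $\mathbf K_\infty$-level structure at $\infty$, where $\nabla\in d+(\psi+\mathfrak g((\tau))_{\le0})\,d\tau/\tau$;
* Iwahori level structure at $0$, where $\nabla$ has a simple pole with residue in the nilradical of the Borel subgroup $\mathsf B$.

Let $H$ be the maximal torus centralising $\psi(1)$. The stack $\mathcal M(\beta)$ classifies $G$-local systems on the circle with a cyclic chain of Borel reductions, in the relative positions given by the Stokes braid $\beta$ of $\psi$. It has a monodromy map to $[G/G]$ and a formal monodromy map to the twisted adjoint quotient of $H$. With $\sigma$ as in the proof below, the Betti space is
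$$\mathcal M_{\mathrm{Bet},\psi}=\mathfrak h^\sigma\times_{[\sigma^{-1}H/H]}\mathcal M(\beta)\times_{[G/G]}[\mathsf U/\mathsf B].$$
Here $\mathsf U$ is the unipotent radical of $\mathsf B$, and we normalise the exponential map from $\mathfrak h^\sigma$ as $\nu\mapsto h_\nu$. The enhanced map $\widetilde{\mathrm{RH}}$ records the formal residue with its formal solution, the Stokes flags, and the flag at $0$.

**Corollary B.** *The map $\widetilde{\mathrm{RH}}:\mathcal M_{\mathrm{dR},\psi}\to\mathcal M_{\mathrm{Bet},\psi}$ is an analytic isomorphism.*

*Proof.* Choose $N$ so that $\chi=Nx$ is a cocharacter of $G$ and $k=N\varrho$ is an integer. Put
$$\tau=w^N,\qquad \sigma=\chi(\zeta)^{-1},\qquad Q=\varrho^{-1}\psi(1)\,w^{-k}.$$
Conjugation by $\chi(w)^{-1}$ identifies the graded piece of degree $a$ with the equivariant monomials of degree $-Na$. So this gauge transformation carries $\mathbf K_\infty$ to $\mathcal K$, and the condition at $\infty$ to $A\in\mathcal A$, for the framed residue condition. At $0$, take $N=1$, $Q=0$, $P=\mathsf B$ and $\lambda=0$. With $T$ a point, we get $\mathcal M_{\mathrm{dR},\psi}=\mathcal M$.

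At $\infty$, the groups $\mathsf B_j=HU_j$ are Borel subgroups. The reduction $Y_j\mathsf B_j$ is the Stokes flag, given by growth in the direction $\theta_j$.

A pair of flags in the relative position of $(\mathsf B_{j-1},\mathsf B_j)$ is a reduction to $\mathsf B_{j-1}\cap\mathsf B_j=HV_j$. Choose frames for these reductions, and use $H$ to make consecutive frames differ by elements of $U_j$. The chain then closes up as in (4), with a unique $h\in\sigma^{-1}H$ in place of $h_\nu$. The remaining freedom is $H\ltimes\prod V_j$, so
$$\mathcal M(\beta)=\Big[\Big(\sigma^{-1}H\times\prod_{j=1}^mU_j\Big)\Big/\Big(H\ltimes\prod_{j=1}^mV_j\Big)\Big],$$
with formal monodromy $h$ and monodromy $hu_m\cdots u_1$.

The fibre product with $\mathfrak h^\sigma$ sets $h=h_\nu$ and removes the quotient by $H$. At $0$ we have $P_\lambda=\mathsf B$, and $\nu\mapsto e^{2\pi i\nu}$ identifies $\mathfrak n_\lambda$ with $\mathsf U$. The fibre product over $[G/G]$ imposes (3). Thus $\mathcal M_{\mathrm{Bet},\psi}=\mathcal R$ and $\widetilde{\mathrm{RH}}=\mathrm{RH}^+$. Theorem A(a) applies. ∎

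As observed in the introduction of [BBMY], it follows that $\mathcal M_{\mathrm{Bet},\psi}$ has the same cohomology as the affine Springer fibre of $\psi$.
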